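\documentclass[a4paper,12pt,reqno]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=1.2in]{geometry}
\numberwithin{equation}{section}

\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\HH}{H}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\spe}{sp}
\DeclareMathOperator{\dlog}{dlog}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cC}{\mathcal{C}}

\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\theoremstyle{plain}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{mainthm}{Theorem}
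\renewcommand{\themainthm}{\Alph{mainthm}}

\title{Irrational cubic fourfolds in characteristic $2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a smooth cubic fourfold in characteristic $2$ is irrational if every surface on it is numerically proportional to a linear section. This covers the very general cubic fourfold, and examples over $\FF_2$. We also prove that the Fermat and the very general cubic fivefold in characteristic $2$ are irrational. The proof counts rational curves modulo $2$, and uses neither weak factorisation nor quantum cohomology.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The irrationality of smooth cubic threefolds is due to Clemens and Griffiths \cite{CG} over $\mathbb{C}$, to Murre \cite{Mu} in characteristic different from $2$, and to Ciurca \cite{Ci} in characteristic $2$. In the next dimension, Katzarkov, Kontsevich, Pantev and Yu \cite{KKPY} proved that the very general complex cubic fourfold is irrational. We prove the corresponding result in characteristic $2$. Recall that a variety is \emph{ruled} if it is birational to $Y\times\PP^1$ for some $Y$.

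\begin{mainthm}\label{A}
Let $X$ be a smooth cubic fourfold over an algebraically closed field of characteristic $2$. Suppose that the group of codimension $2$ cycles modulo numerical equivalence has rank one. Then $X$ is not ruled, and so is not rational. In particular, there are geometrically irrational smooth cubic fourfolds over $\FF_2$, and the very general cubic fourfold in characteristic $2$ is irrational.
\end{mainthm}

\noindent To our knowledge, no smooth cubic hypersurface of dimension at least $4$ was known to be geometrically irrational in any positive characteristic. Ruledness specialises, so Theorem \ref{A} implies the irrationality of the very general complex cubic fourfold. There is no such implication in the other direction.

The proof in \cite{KKPY}, like its refinement in \cite{Gu}, combines weak factorisation with Iritani's blow-up formula for quantum cohomology \cite{Ir}, both over $\mathbb{C}$. Resolution of singularities in positive characteristic has recently been announced (see \cite{JS}), but we do not use it. Degeneration methods now reach very general hypersurfaces of degree at least $4$ in arbitrarily large dimension \cite{Ho,BBPZ}. For cubics they have so far succeeded only in dimension three \cite{EGFS}.

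Our method also applies one dimension higher.

\begin{mainthm}\label{B}
The Fermat cubic fivefold over an algebraically closed field of characteristic $2$ is not ruled. Hence the very general cubic fivefold in characteristic $2$ is irrational.
\end{mainthm}

\noindent Both results follow from a criterion which holds in every dimension. We write $h$ for the hyperplane class.

\begin{mainthm}\label{C}
Let $X$ be a smooth cubic hypersurface of dimension $n\geq 3$ over an algebraically closed field of characteristic $2$. If $\CH^r(X)/2$ is spanned by $h^r$ for every $r$, then $X$ is not ruled.
\end{mainthm}

\noindent Every smooth cubic threefold satisfies this hypothesis, so we also obtain a proof of the irrationality theorem of \cite{Ci} without Prym varieties. We have not verified the hypothesis for any $n\geq6$. We obtain nothing in odd characteristic, and nothing about stable rationality.

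\subsection{The method, and the role of characteristic $2$}
We count rational curves through the generic point of $X$ which meet prescribed divisors over $X$ and carry one marked point. If $X$ is ruled, one of these counts equals $1$. We show that all of them are even.

Consider an odd count of smallest size. When the divisors or the cubic vary, curves may break. However, the broken curves are enumerated by smaller counts, which are even. So the parity of the smallest odd count is a deformation invariant. The hypothesis on Chow groups lets us deform the divisors to weighted blow-ups of linear sections. These lift to a real cubic whose real locus has a sphere as a component. There, complex conjugation acts freely on the curves being counted, which is a contradiction.

It is essential that the modulus equals the characteristic. A family of rational curves can become inseparable in the limit, and then we lose control of it. In characteristic $2$ the relevant inertia group is a pro-$2$ group, so such curves occur in even numbers.

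Several ingredients have precedents. The induction on a minimal count follows the pattern of Hu, Li and Ruan's proof that symplectic uniruledness is a birational invariant \cite{HLR}. Naive counts of curves with contact conditions given by valuations were used by Keel and Yu \cite{KY}. Divisibility properties of generic hypersurfaces over their fields of definition were studied by Chatzistamatiou and Levine \cite{CL}, and the use of a disconnected real locus goes back to Comessatti and Segre. Our use of jets follows Denef and Loeser \cite{DL}, and the first step of Proposition \ref{reduction} is a form of the ruled residue theorem \cite{Oh}.

\subsection*{Outline of the paper}
In \S2 we define the counts and show that a ruled cubic has an odd one. In \S3 we determine how the counts specialise. In \S4 we reduce the conditions on the curves to standard ones. In \S5 we prove Theorem \ref{C}, compute the required Chow groups, and deduce Theorems \ref{A} and \ref{B}.

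\subsection{Conventions}
The field $k$ is algebraically closed of characteristic $2$, and $X\subset\PP^{n+1}_k$ is a smooth cubic with $n\geq3$. Thus $\Pic X=\mathbb{Z}h$ and $\omega_X=\cO(1-n)$. We put $F=k(X)$ and fix a separable closure $F^s$.

\section{Germs and rulings}
In this section we set up the counting problem. Everything here is valid over any algebraically closed field, and we will later apply it over fields other than $k$.

\subsection{Germs}
A limit of embedded curves can be a multiple cover. We therefore need divisors on finite covers of $X$, as well as divisors on birational models.

\begin{definition}
A \emph{chart} is a morphism $\pi:U\to X$ from a smooth variety, together with a smooth prime divisor $\Delta=\{t=0\}$, such that $\pi$ is \'etale outside $\Delta$. Its \emph{germ} is the strict henselisation $A=\cO^{sh}_{U,\Delta}$ with the inclusion $F\subset\Frac A$. Germs are taken up to isomorphism over $F$. The \emph{centre} of $A$ is the closure of $\pi(\Delta)$. We write $j(A)$ for the order of the Jacobian of $\pi$ along $\Delta$, and call $A$ \emph{special} if $j(A)>0$.
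\end{definition}

The germs which are not special correspond to the prime divisors of $X$. We will use the following standard form of Newton's method, compare \cite[Lemma 3.4]{DL}. It holds for charts over any base ring.

\begin{lemma}\label{newton}
Let $\pi$ be a chart with Jacobian of order $j$, and let $l\geq 2j+2$. Let $S$ be a ring which is complete with respect to a non-zero-divisor $z$. Let $w\in X(S)$, and let $g\in U(S/z^l)$ be a lift of $w$ such that $g^*t$ generates $(z)$. Then there is a unique lift of $w$ to $U(S)$ congruent to $g$ modulo $z^{l-j}$.
\end{lemma}

Sending $g$ to the truncation of this exact lift is a retraction, and its fixed points correspond to the exact lifts. So in any family, exact lifts are parametrised by a closed subscheme of the scheme of lifts modulo $z^l$.

\begin{lemma}\label{scheme}
Fix charts $(U_i,\Delta_i)$ and integers $e,k_i$. There is a scheme $\mathcal{S}$ of finite type which parametrises the following data: a map $w:\PP^1\to X$ of degree $e$, disjoint divisors $D_i\subset\PP^1$ of degrees $k_i$, and lifts $g_i$ of $w$ to $U_i$ on the completions along $D_i$, with $g_i^*\Delta_i=D_i$. Its tangent space at such a point embeds in $\HH^0(\mathcal{T})$, where $\mathcal{T}$ is the vector bundle obtained by gluing $w^*T_X$ to the $g_i^*T_{U_i}$.
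\end{lemma}
\begin{proof}
The first statement follows from the preceding remark. A first order deformation of $w$ and the $g_i$ is a section of $\mathcal{T}$, and it determines the deformation of $D_i=g_i^*\Delta_i$.
\end{proof}

\subsection{Rulings}
\begin{definition}
A \emph{ruling} of $X$ is a pair $(M,P_0)$ as follows. The field $M$ satisfies $F\subset M\subset F^s$, and is the function field of $C=\PP^1_\kappa$ for a separably closed field $\kappa\supset k$. The \emph{marked point} $P_0$ is a $\kappa$-rational point of $C$.
\end{definition}

Choose $y_1,\dots,y_{n-1}\in\kappa$ whose differentials form a basis of $\Omega_{\kappa/k}$. Together with a coordinate on $C$ they form a separating basis of $M$, so $\kappa=k(y)^s$. Hence $C$ is a limit of smooth $n$-folds under \'etale maps, and
\begin{equation}\label{tangent}
T_{C/k}\cong\cO(2)\oplus\cO^{n-1}.
\end{equation}
The inclusion $F\subset M$ gives a morphism $C\to X$. For a closed point $P\in C$, the henselisation $A_P$ of $\cO_{C,P}$ is a germ. Only finitely many $A_P$ are special. The degree $\deg P=[\kappa(P):\kappa]$ is a power of the characteristic exponent.

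The \emph{type} of the ruling is the pair $(A_0,\tau)$, where $A_0=A_{P_0}$ and
$$\tau=\sum_{P\neq P_0,\ A_P\text{ special}}\deg P\cdot A_P=\sum_A k_AA$$
is a formal sum of special germs. Its \emph{size} is $(e,m)$, where $e=h\cdot C$ and $m=\sum k_A$. We order sizes lexicographically. The type determines the size, since \eqref{tangent} gives
$$(n-1)e=2+j(A_0)+\sum k_Aj(A).$$

\begin{proposition}\label{finite}
There are finitely many rulings of each type.
\end{proposition}
\begin{proof}
The inclusion $M\subset F^s$ gives a point $p\in C(F^s)$ over the generic point $\eta\in X(F^s)$. Choose charts for the germs in the type, and a coordinate on $C_{F^s}$ with $p=\infty$. We obtain a point of the closed subscheme $\{w(\infty)=\eta\}$ of $\mathcal{S}_{F^s}$. Here $\mathcal{T}=T_{C/k}$, so by \eqref{tangent} the tangent space has dimension at most $h^0(\mathcal{T}(-\infty))=2$. The orbit of this point under $\mathrm{Aut}(\PP^1,\infty)$ has dimension $2$, so it is dense in a component. Hence only finitely many orbits occur.

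The orbit determines the ruling. Indeed, $\kappa$ is the algebraic closure in $F^s$ of the field of definition of the image curve. An isomorphism $C_{F^s}\to C'_{F^s}$ over $X$ is then defined over $\kappa$, and if it matches $p$ with $p'$ then $M=M'$.
\end{proof}

Let $V$ be the $\FF_2$-vector space with the germs as a basis, graded by $j$. Let $V_+$ be the span of the special germs and $\Gamma(V_+)$ its divided power algebra. The elements $A_0\otimes\prod\gamma_{k_A}(A)$ form a basis of $V\otimes\Gamma(V_+)$ indexed by types. Define a linear form
$$N:V\otimes\Gamma(V_+)\to\FF_2$$
by sending a type to the number of rulings of that type, modulo $2$.

\begin{proposition}\label{ruled}
If $X$ is ruled then $N\neq0$.
\end{proposition}
\begin{proof}
Write $F=k(Y)(t)$. Put $\kappa=k(Y)^s$ and $M=\kappa(t)$, and let $P_0$ be the point $t=0$. We show that any ruling $(M',P_0')$ of the same type equals this one.

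Let $y\in k(Y)$ be non-constant. It is given by a pencil in some $|ch|$ whose base ideal $\mathfrak{b}$ has codimension at least $2$. Its degree as a function on the curve of a ruling is
$$ce-\sum_P\deg P\cdot\ord_P(\mathfrak{b}).$$
Only special germs contribute to the sum, so this degree depends only on the type. It is zero for $M$, and hence for $M'$. Thus $k(Y)\subset\kappa'$, which gives $\kappa'=\kappa$ and $M'\supset M$. Both curves have degree $e$, so $M'=M$. Finally, $P_0$ is the only point of $C$ inducing the valuation $\ord_t$ on $F$, so $P_0'=P_0$.
\end{proof}

\section{Specialisation of rulings}
In this section we compare $N$ with the corresponding linear form on the generic fibre of a family.

Let $R_0$ be either the henselisation of $\PP^1_k$ at a closed point, or the ring $W(k)$ of Witt vectors. Let $K$ be an algebraic closure of $\Frac R_0$, and let $\cX$ be a smooth cubic over $R_0$ with special fibre $X$. We write $F_K$, $V_K$ and $N_K$ for the objects attached to $\cX_K$. The letter $R$ denotes the normalisation of $R_0$ in a finite subextension of $K$, with uniformiser $\varpi$. We enlarge $R$ when convenient, and identify objects which become isomorphic after doing so.

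\subsection{Deformations of germs}
\begin{definition}
Let $A$ be a germ on $X$. Let $\cU$ be a normal flat $R$-scheme of finite type with smooth generic fibre, equipped with a rational map to $\cX$. Let $\cO$ be its strict henselisation at a codimension $2$ point lying in the special fibre. Suppose that $\cO/\varpi$ is a domain, and that the map to $\cX$ is defined and \'etale at the prime $(\varpi)$. A \emph{deformation} of $A$ is such a ring $\cO$ together with an isomorphism over $F$ between $A$ and the normalisation of $\cO/\varpi$. It is \emph{regular} if $\cO/\varpi=A$, and \emph{trivial} if $\cO$ is a strict henselisation of $\cX$.
\end{definition}

After enlarging $R$, a horizontal prime divisor $H$ of $\cO$ defines a germ $B_H$ on $\cX_K$. Let $\ell_H$ be the length of $\cO_H/\varpi$, and put
$$\tau(\cO)=\sum_{B_H\text{ special}}\ell_HB_H.$$
Suppose that $\cO$ is regular. The map to $\PP^{n+1}$ is given by elements of $\cO$ with no common factor. Let $b$ be the least order of their images in $A$, so that $b=0$ exactly when the map is a morphism. Pull back a generator of $\omega_{\cX/R}(n-1)$ and restrict its divisor to the special fibre. This gives
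\begin{equation}\label{jac}
\sum_H\ell_H\,j(B_H)=j(A)+(n-1)b.
\end{equation}
In particular, a regular deformation with $\tau(\cO)=0$ is trivial.

A \emph{simple deformation} of $A$ to $B$ is a regular deformation with $b=0$, together with a horizontal prime $\cD$ such that $\ell_\cD=1$, $B_\cD=B$, and no other horizontal prime is special. Equivalently, it comes from a chart $(\cU,\cD)\to\cX$ which is smooth over $R$ and has Jacobian divisor $j\cD$. In this case $j(A)=j(B)=j$.

\begin{lemma}\label{simple}
\begin{enumerate}[(1)]
\item There are finitely many simple deformations to a given germ $B$ on $\cX_K$.
\item If $\cX=X\times\Spec R_0$ and $B=A_K$, the only one is the constant deformation of $A$.
\end{enumerate}
\end{lemma}
\begin{proof}
Fix $l\geq2j+2$. Represent a simple deformation by $(\cU,\cD)$, where both fibres of $\cD$ are geometrically irreducible. Let $J(\cU)$ be the smooth $R$-scheme of jets $g$ modulo $z^l$ in $\cU$ with $g^*\cD=(z)$. It maps to the scheme of jets of $\cX$. On each fibre over $R$, the differential of this map has a kernel of dimension $j$. This kernel consists of perturbations divisible by $z^{l-j}$, on which the map is linear. So on each fibre the closure of the image has codimension $j+1$. These closures depend only on the germs, and we call them $Z(B)$ and $Z(A)$.

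It follows that $Z(A)$ is a component of the limit of $Z(B)$. The special fibre of $J(\cU)$ therefore induces a valuation on $K(Z(B))$ centred at a generic point of this limit. There are finitely many such valuations, and in case (2) there is only one. We claim that the valuation determines $\cO$ up to isomorphism over $\cX$.

Suppose that $\cU$ and $\cU'$ induce the same valuation. Embed the function fields of $J(\cU)$ and $J(\cU')$ in a common valued extension of $K(Z(B))$. Over its valuation ring we obtain jets $g$ and $g'$ with the same image in $\cX$, where $g$ is generic in both fibres. Use \'etale coordinates on $\cU$ to extend all jets to arcs. By Lemma \ref{newton}, the lifts of these arcs from $\cX$ to $\cU'$ transverse to $\cD'$ form a scheme of finite type over $J(\cU)$. It is unramified, since a chart is \'etale at the generic point of such an arc. The pair $(g,g')$ gives a component which dominates $J(\cU)$ and meets the special fibre. As $J(\cU)$ is normal, this component is \'etale over $J(\cU)$. So lifts exist \'etale locally on an open set $J^\circ$ meeting the special fibre.

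Let $\Lambda$ be the quotient of $\cO$ corresponding to $\cD$. Since $J(\cU)$ is open in an affine space over $\cD$, it has a section over $\Lambda$ which lands in $J^\circ$. The associated arc identifies $\Lambda[[z]]$ with the completion of $\cO$ along $\cD$, and it lifts to $\cU'$. The lift is defined over $\cO$, because $\cO$ is algebraically closed in its completion. It is \'etale, because the two Jacobians have the same order. This proves the claim.

Finally, an automorphism of $A$ which fixes the function field of the special fibre of $\cU$ lifts to $\cO$. So each $\cO$ carries finitely many structures of deformation of $A$. In case (2) every automorphism lifts.
\end{proof}

The proof applies to any smooth variety in place of $X$. Applied to constant deformations, it also shows that
\begin{equation}\label{determined}
\text{a germ $A$ is determined by $j(A)$ and $Z(A)$.}
\end{equation}

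\begin{definition}
The \emph{specialisation map} $\spe:V_K\to V$ sends $B$ to the sum of the germs $A$, taken over all simple deformations of some $A$ to $B$.
\end{definition}

This map preserves $j$. It therefore induces a map $V_K\otimes\Gamma(V_{K,+})\to V\otimes\Gamma(V_+)$ which preserves sizes, and which we also denote by $\spe$.

\subsection{Reduction of a ruling}
Let $\nu$ be the valuation of $F_K$ given by the special fibre. Extend it to $F_K^s$ and let $I$ be the inertia group. The value group of $F_K$ is divisible, so $I$ is a pro-$2$ group. Its fixed field $F_K^{sh}$ has residue field $F^s$. The group $I$ permutes the rulings of $\cX_K$ of each type, so modulo $2$ we need only count the fixed ones. We now describe these by local data. The marked point needs extra care, because the limit curve can be pinched there.

\begin{definition}\label{marked}
A \emph{marked deformation} of $A$ consists of a deformation $\cO$, a horizontal prime $\cD$ with $\ell_\cD=1$, and a pro-$2$ Galois extension $E$ of the henselisation of $K\cdot\Frac\cO$ at $\cD$, subject to the following conditions.
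\begin{enumerate}[(i)]
\item The ring $\cO/\varpi$ is the preimage in $A$ of a subfield $\kappa^\flat$ of the residue field $\kappa_0$ of $A$.
\item The field $E$ contains the strict henselisation at $\cD$. It is totally ramified over it, of some finite degree $g$, with different exponent $2g-2$. If $\operatorname{char}K=0$ then $g=1$.
\item No non-trivial \'etale double cover of $\Spec\cO\setminus\cD$ splits over $E$, for any $R$.
\end{enumerate}
Its \emph{index} is $\mu=g[\kappa_0:\kappa^\flat]$. Its \emph{generic germ} is the valuation ring of $E$. We write $\tau'(\cO)$ for $\tau(\cO)$ with the term of $\cD$ omitted.
\end{definition}

A simple deformation is a marked deformation of index $1$, with (iii) holding by purity. Call a germ on $\cX_K$ \emph{admissible} if either $\operatorname{char}K=2$, or it has no automorphism of order $2$ acting trivially on its residue field.

\begin{proposition}\label{reduction}
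Let $B_0$ be admissible. The $I$-fixed rulings of $\cX_K$ of type $(B_0,\tau)$ correspond bijectively to the following data:
\begin{itemize}
\item a ruling $(M_0,P_0)$ of $X$;
\item a marked deformation $\cO_0$ of $A_{P_0}$ with generic germ $B_0$;
\item a regular deformation $\cO_P$ of $A_P$ for each $P\neq P_0$, almost all trivial;
\end{itemize}
subject to the equation
\begin{equation}\label{typeeq}
\tau=g\,\tau'(\cO_0)+\mu\sum_{P\neq P_0}\deg P\cdot\tau(\cO_P).
\end{equation}
The degrees $e$ and $e_0$ of the two rulings satisfy $e\geq\mu e_0$. If $e=e_0$ then $b=0$ at every point.
\end{proposition}
\begin{proof}
\emph{Step 1: the limit curve.} Let $M=\kappa(C)$ be an $I$-fixed ruling. Put $L=M^I$ and $Y=\kappa^I$. Then $G=\Gal(M/\kappa L)$ is a finite $2$-group of automorphisms of $C$ fixing the marked point. In characteristic $0$ it is trivial, by admissibility. In characteristic $2$ it consists of translations. In both cases $C\to C/G$ is \'etale outside the marked point. By Galois descent, $L$ is the function field of $\PP^1_Y$, with a marked $Y$-point.

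The field $Y$ is algebraically closed in $F_K^{sh}$, so it is strictly henselian. By Abhyankar's inequality its residue field has transcendence degree $n-1$. This residue field lies in $F^s$, so it has finite inseparable degree over a purely transcendental subfield. Since $\varpi$ is a uniformiser at each finite level, $Y$ is the strict henselisation of a finitely generated extension of $K$. So the curve and its map to $\cX$ are defined over the fraction field of a strictly henselian excellent discrete valuation ring $\Lambda\supset R$, with uniformiser $\varpi$. Let $\kappa^\flat$ be the residue field of $\Lambda$.

The valuation $\nu$ defines a component of some model of $\PP^1$ over $\Lambda$. Contract all other components \cite[\S6.7]{BLR}. We obtain a normal projective model $\cC$ with integral special fibre $C^\flat$. It is dominated by an iterated blow-up of $\PP^1_\Lambda$ at closed points, so $\HH^1(\cC,\cO)=0$. Therefore
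\begin{equation}\label{genus}
\HH^0(C^\flat,\cO)=\kappa^\flat,\qquad\HH^1(C^\flat,\cO)=0.
\end{equation}
Let $C_0$ be the normalisation of $C^\flat$ and $\kappa_0$ its field of constants. By \eqref{genus}, we have $\HH^1(C_0,\cO)=0$, and the torsion sheaf $\cO_{C_0}/\cO_{C^\flat}$ has dimension $[\kappa_0:\kappa^\flat]-1$ over $\kappa^\flat$. The marked section $\cD$ meets $C^\flat$ in a $\kappa^\flat$-point. The residue fields above this point contain $\kappa_0$, so they already account for the whole of this dimension. Hence there is a single point $P_0$ above it, which is $\kappa_0$-rational. Moreover (i) holds there, and $C^\flat$ is normal elsewhere.

Thus $C_0=\PP^1_{\kappa_0}$. Its function field $M_0$ lies between $F$ and $F^s$, so $(M_0,P_0)$ is a ruling. The henselisations of $\cC$ at closed points give the deformations. We take $E$ to be the henselisation of $M$ at the marked point. Condition (ii) follows from Riemann--Hurwitz, with $g=|G|$.

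\emph{Step 2: the meaning of (iii).} Let $L\subset F^{sh}_K$ have a model $\cC$ of the kind just described. Let $M/L$ be a pro-$2$ Galois extension which is rational over $Y^s$ and unramified outside the marked point. We claim that $M^I=L$ if and only if (iii) holds.

If $M^I\neq L$, then $M^I$ contains a quadratic extension of $L$. By purity it defines an \'etale double cover of $\cC\setminus\cD$, and this splits over $E$. Its restriction to $\Spec\cO_0\setminus\cD$ is non-trivial, since otherwise it would be \'etale over $\cC$, which is simply connected. So (iii) fails.

Conversely, take a cover violating (iii). On the special fibre it gives an Artin--Schreier class over $\Frac A_{P_0}$. This is represented by a polynomial on $C_0\setminus P_0=\mathbb{A}^1_{\kappa_0}$. Lift the resulting \'etale cover to the formal completion of $\cC\setminus P_0$, and glue it to the normalisation of $\cO_0$ in the given cover. By formal GAGA we get a non-trivial double cover of $\cC_{\widehat\Lambda}$, \'etale outside $\cD$. Its pullback to $C$ is \'etale everywhere, hence geometrically trivial. Completing $\Lambda$ does not change the absolute Galois group of its fraction field. So the cover comes from a quadratic subextension of $M/L$. This is unramified at $\nu$, and therefore $M^I\neq L$.

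\emph{Step 3: gluing.} Now start from data as in the statement. Let $C^\flat$ be obtained by pinching $C_0$ at $P_0$ as in (i), so that \eqref{genus} holds. Remove $P_0$ and the points with non-trivial deformations. The remaining open curve is pro-\'etale over $X$, so it lifts uniquely over each $\cX\otimes R/\varpi^i$. By the same uniqueness, these lifts glue canonically to the rings $\cO_P/\varpi^i$. We obtain a flat formal $R$-scheme with special fibre $C^\flat$.

By \eqref{genus}, its ring of functions $\widehat\Lambda$ is a complete discrete valuation ring with $\widehat\Lambda/\varpi=\kappa^\flat$. The formal scheme is a proper curve over $\widehat\Lambda$, so it comes from a normal projective curve $\widehat\cC$. The divisor $\cD$ is a section. So the generic fibre is $\PP^1$, and $\widehat\Lambda$ is the completion of the quotient $\Lambda$ of $\cO_0$ corresponding to $\cD$. The homogeneous coordinates of $\cX$ glue to sections of a coherent sheaf of rank one. By formal GAGA they define a map $w:\PP^1\to\cX$ over $\Frac\widehat\Lambda$.

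\emph{Step 4: descent from the completion.} The generic fibres of the schemes $\cU$ provide charts. With these, $w$ defines a point of the scheme $\mathcal{S}$ of Lemma \ref{scheme}. By construction $\mathcal{T}$ is the sheaf of continuous $R$-derivations of the generic fibre of $\widehat\cC$, so $\mathcal{T}\cong\cO(2)\oplus\cO^{n-1}$. Let $t$ be a local equation for $\cD$ in its chart. Normalise the coordinate $z$ on $\PP^1$ by requiring that the marked point is $z=0$ and that $g_0^*t\equiv z\pmod{z^3}$.

A section of $\mathcal{T}$ vanishing at $z=0$ lies in $\cO(2)$, and it is zero if it preserves this normalisation. So the normalised subscheme of $\mathcal{S}$ is unramified at our point over the divisor of the chart, via $g_0(0)$. Since $\Frac\Lambda$ is separably closed in $\Frac\widehat\Lambda$, the map $w$ is defined over $\Frac\Lambda$. Put $Y=K\cdot\Frac\Lambda$ and $L=Y(z)$. Then $F_K\subset L\subset F_K^{sh}$. The model of $L$ attached to $\nu$ has completion $\widehat\cC$. Its henselian local rings are the given $\cO_P$, since both consist of the elements of the completed local ring which are algebraic over $F_K$.

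If $\operatorname{char}K=0$, put $M=Y^sL$. If $\operatorname{char}K=2$, the fundamental group of $\mathbb{A}^1_Y$ and the Galois group of its henselisation at infinity have the same maximal pro-$2$ quotient \cite[\S1.4]{Ka}. So $E$ extends uniquely to a Galois extension $M/L$ with the same group, unramified outside the marked point. By (ii) and Riemann--Hurwitz, $M$ is rational over $Y^s$. Thus $M$ is an $I$-fixed ruling, and $M^I=L$ by Step 2.

The two constructions are inverse to each other. We have just recovered the data from $M$. In the other direction, the data of a ruling glue to the completion of its model $\cC$, and $L$ is recovered from this completion by taking the elements algebraic over $F_K$.

\emph{Step 5: numerical data.} A horizontal prime $H$ at $P\neq P_0$ has degree $\ell_H[\kappa(P):\kappa^\flat]$ over $Y$, and one at $P_0$ has degree $\ell_H$. Passing from $L$ to $M$ multiplies these by $g$, which gives \eqref{typeeq}. A general ratio of linear forms has degree $e/g$ on $\PP^1_Y$, and its reduction has degree $[\kappa_0:\kappa^\flat]e_0$ on $C^\flat$. Hence $e\geq\mu e_0$. If $\mu=1$ then $\cC=\PP^1_\Lambda$ and $e=e_0+\sum_P b(\cO_P)\deg P$.
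\end{proof}

\subsection{Invariance of a minimal count}
\begin{proposition}\label{invariance}
Suppose that $N$ vanishes on all types of size less than $(e,m)$. Then $N_K=N\circ\spe$ on every type $(B_0,\tau)$ of size $(e,m)$ with $B_0$ admissible.
\end{proposition}
\begin{proof}
By Propositions \ref{finite} and \ref{reduction}, only finitely many deformations occur in $I$-fixed rulings of this type. Add to these the simple deformations to the germs of the type, and call the resulting finite set $\mathfrak{D}$. It is stable under automorphisms of the germs on $X$. For a germ $A$ on $X$ put
$$\Phi_A(x)=\sum x^{\tau(\cO)}\in\FF_2[x_B],$$
where $\cO$ runs over the regular deformations of $A$ which are trivial or lie in $\mathfrak{D}$.

Fix a ruling of $X$ and a marked deformation $\cO_0\in\mathfrak{D}$. Let $k_A$ be the total degree of the points $P\neq P_0$ with germ $A$. Modulo $2$, the number of ways to choose the remaining deformations is the coefficient of $x^\tau$ in
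$$x^{g\tau'(\cO_0)}\prod_{P\neq P_0}\Phi_{A_P}(x^{\mu\deg P})=x^{g\tau'(\cO_0)}\prod_A\Phi_A(x^\mu)^{k_A}.$$
The equality holds because each $\deg P$ is a power of $2$. For special $A$, the number $k_A$ is part of the type. If $A$ is the germ of a prime divisor $D\in|ch|$, then $k_A$ is determined by the type through $\sum_P\deg P\cdot\ord_P(D)=ce_0$. So the contribution of a ruling of $X$ depends only on its type. By hypothesis, the types of size less than $(e,m)$ contribute zero.

Consider the other contributions. Here $e_0=e$, so $\mu=1$ and $b=0$ everywhere. By \eqref{jac}, $\tau(\cO_P)\neq0$ exactly when $A_P$ is special. So \eqref{typeeq} gives $m_0\leq m$, with equality only if $\cO_0$ and all non-trivial $\cO_P$ are simple. Write $\spe(B)=\sum s_{AB}A$. We conclude that $N_K(B_0,\tau)$ is the coefficient of $x^\tau$ in
$$\sum N\Big(A_0,\sum k_AA\Big)\,s_{A_0B_0}\prod_A\Big(\sum_Bs_{AB}x_B\Big)^{k_A},$$
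where the sum is over types of size $(e,m)$. By the duality between symmetric and divided powers, this coefficient is $N(\spe(B_0,\tau))$.
\end{proof}

\section{Reduction to monomial germs}
In this section we show that a minimal count only sees weighted blow-ups, and sees their centres only up to rational equivalence.

\subsection{Negligible elements}
Suppose that $N\neq0$, and let $(e,m)$ be the least size in which it is non-zero. From now on we restrict $N$ and $N_K$ to this size, and extend them by zero to all other sizes. Call a homogeneous element $v\in V$ \emph{negligible} if $N$ vanishes on $v\otimes\Gamma(V_+)$ and, when $v\in V_+$, also on $V\otimes\gamma_i(v)\Gamma(V_+)$ for all $i\geq1$. The negligible elements form a subspace in each degree, and $N$ factors through the quotient of $V$ by their span.

\begin{lemma}\label{negligible}
Let $K=\overline{k(s)}$, and let $\spe,\spe':V_K\to V$ be the specialisation maps of the constant family at two valuations of $K$ over $k$. Then $\spe(u)-\spe'(u)$ is negligible for every homogeneous $u\in V_K$.
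\end{lemma}
\begin{proof}
By Lemma \ref{simple}(2), both maps are left inverse to the base change map $V\to V_K$. Put $v=u-\spe'(u)_K$. Then $\spe'(v)=0$, so $v$ is negligible for $N_K=N\circ\spe'$. Since also $N_K=N\circ\spe$, and $\spe$ is surjective, $\spe(v)$ is negligible for $N$.
\end{proof}

To organise an induction, consider the map $\pi^*\Omega_X\to\Omega_U(\log\Delta)$ at a germ $A$. Let $d_i(A)$ be the least order of its $i\times i$ minors, and put $\delta(A)=\sum_id_i(A)$. We have $0\leq\delta(A)\leq n(j(A)+1)$. The number of indices with $d_i=0$ is the rank of the differential of $\Delta\to X$. For a simple deformation of $A$ to $B$ the minors are divisible by $t^{d_i(B)}$, so
\begin{equation}\label{semi}
d_i(A)\geq d_i(B)\quad\text{for all }i.
\end{equation}

\subsection{Monomial germs}
Let $Z\subset X$ be a subvariety of codimension $r\geq1$. We call $x=(x_1,\dots,x_n)$ \emph{coordinates for $Z$} if they are \'etale coordinates at the generic point of $Z$, and $x'=(x_{r+1},\dots,x_n)$ restricts to a separating basis of $k(Z)$. Then $x'$ determines a coefficient field $k(Z)\subset\cO^h_{X,Z}$. For $i\leq r$, let $\xi_i$ be the element of this field given by $x_i|_Z$, and put $y_i=x_i-\xi_i$.

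Let $a=(a_1,\dots,a_r)$ be positive integers, not all even. The \emph{monomial germ} $A(Z,x,a)$ is the germ with centre $Z$ such that $\ord y_i=a_i$, and such that the forms $\dlog y_i$ and $dx'$ are a basis of the logarithmic differentials. It exists and is unique. Indeed, suppose that $a_1$ is odd, and put
\begin{equation}\label{standard}
t=y_1^{1/a_1},\qquad u_i=y_i/t^{a_i}\quad(2\leq i\leq r).
\end{equation}
Then the conditions say that $(t,u,x')$ are \'etale coordinates with $\Delta=\{t=0\}$. The numbers $j$ and $d_i$ of a monomial germ depend only on $a$, and we write $\delta(a)$ for its value of $\delta$.

The same definition applies on $\cX_K$. In characteristic $0$ monomial germs are admissible, since an automorphism acting trivially on the residue field multiplies $t$ by an $a_1$-th root of unity. We extend the notation $A(Z,x,a)$ linearly to cycles $Z$.

\begin{lemma}\label{monospec}
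Let $\cX$ be as in \S3, let $Z\subset\cX_K$ be a subvariety, and let $Z_0$ be its specialisation as a cycle. Suppose that $x$ are coordinates for $Z$ which are regular along, and reduce to coordinates for, each component of $Z_0$. Then
$$\spe A(Z,x,a)=A(Z_0,x,a)+(\text{germs with }\delta>\delta(a)).$$
\end{lemma}
\begin{proof}
Let $\cO$ be a simple deformation of $A$ to $A(Z,x,a)$ with $\delta(A)=\delta(a)$. Then equality holds in \eqref{semi}, so $\Delta\to X$ has rank $n-r$. Hence the centre of $A$ is a component $Z'$ of $Z_0$, and $x':\cD\to\mathbb{A}^{n-r}_R$ is smooth.

Let $\Lambda'\subset\cO$ be the strict henselisation of $R[x']_{(\varpi)}$. By smoothness, its fraction field is algebraically closed in that of $\cD$. So the restrictions of $x_1,\dots,x_r$ to $\cD$ are elements $\xi_i\in\Lambda'$. They come from a point $\xi$ of $Z$ over $\Frac\Lambda'$ which reduces to $Z'$. Write $x_i-\xi_i=v_it^{a_i}$, where $t$ is an equation for $\cD$. The Jacobian divisor is $j\cD$, so the forms $dv_i+a_iv_i\dlog t$ and $dx'$ are a basis of the relative logarithmic differentials. The first of these would vanish at the closed point if $v_i\in(\varpi,t)$. So every $v_i$ is a unit.

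Therefore $A=A(Z',x,a)$, and \eqref{standard} gives \'etale coordinates on $\cO$ lifting those on $A$. The deformation is thus determined by $\xi$. Conversely, \eqref{standard} defines a deformation for every such $\xi$ with the given reduction.

It remains to count these points. Let $c$ be the multiplicity of $Z'$ in $Z_0$. Over $\Lambda'$, the local piece of the closure of $Z$ at the given point of $Z'$ is finite flat of rank $c$, with \'etale generic fibre. The absolute Galois group of $K\cdot\Frac\Lambda'$ is a pro-$2$ group, so the number of rational points is congruent to $c$ modulo $2$.
\end{proof}

\subsection{Torus degenerations}
Choose coordinates for $Z$ such that $x_1,\dots,x_r$ vanish on $Z$. Then $\cO^h_{X,Z}$ is the henselisation of $k(Z)[x_1,\dots,x_r]$ at the origin. So germs with centre $Z$ can be regarded as germs on $Z\times\mathbb{A}^r$, and the torus $T=\mathbb{G}_m^r$ acts on them.

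\begin{lemma}\label{fixed}
A germ $A$ with centre $Z$ which is fixed by $T(k)$ is monomial.
\end{lemma}
\begin{proof}
Let $E=\Frac A$ and let $q$ be a power of $2$. Since $x$ is a $2$-basis of $E$, there is a grading $E=\bigoplus x^\alpha E_0$ by $\alpha\in(\mathbb{Z}/q)^r$, where $E_0=E^q(x')$. We first show that $A$ and its maximal ideal are graded.

The variety $Z(A)$ is stable under $T$. By \eqref{determined}, the germ $A$ is therefore fixed by the geometric generic point $\lambda$ of $T$. Let $A'$ be the strict henselisation of $U\times T$ along $\Delta\times T$. We obtain a local homomorphism $\psi:A\to A'$ which fixes $x'$ and sends $x_i$ to $\lambda_ix_i$. Here no inseparable extension of $k(T)$ is needed, because $E$ is separable over $k(x)$. The subgroup $\mu_q^r$ acts on $T$ by translation. This grades $A'$ and its maximal ideal, and $\psi$ is homogeneous on fraction fields. The claim follows by taking preimages under $\psi$.

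The ring $A$ is finite free of rank $q^r$ over the discrete valuation ring $A\cap E_0$. Let $\kappa$ be the residue field of $A$. It has transcendence degree $n-1$, and the $x'$ are algebraically independent in it. So $[\kappa:\kappa^q(x')]\leq cq^{r-1}$ for a constant $c$ independent of $q$. Hence the ramification index of $E/E_0$ is at least $q/c$.

The logarithmic differentials of $A$ are generated by the forms $\dlog f$ with $f$ homogeneous, so they have a basis of such forms. Expressed in terms of $\dlog x_i$ $(i\leq r)$ and $dx'$, these have coefficients in $E_0$. The order of the determinant of this change of basis is therefore divisible by the ramification index. It does not depend on $q$, so it is zero. Thus the $\dlog x_i$ and $dx'$ form a basis. One of them has non-zero residue along $\Delta$, so some $\ord x_i$ is odd.
\end{proof}

\begin{proposition}\label{normalform}
Suppose that $\CH^r(X)/2$ is spanned by $h^r$ for all $r$. For each weight vector $a$, of length $r$, choose a homogeneous element
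$$v_a=A(Z_r,x,a)+(\text{germs with }\delta>\delta(a)),$$
where $Z_r$ is a cycle of class $h^r$. Then $V$ is spanned by the $v_a$ and the negligible elements.
\end{proposition}
\begin{proof}
Let $W$ be this span. Fix $j$. We show that each germ $A$ with $j(A)=j$ lies in $W$, by descending induction on $\delta(A)$ and then ascending induction on the dimension of its centre $Z$.

Let $\lambda:\mathbb{G}_m\to T$ be a coordinate cocharacter, and put $B=\lambda(s)A$ over $K=\overline{k(s)}$. Specialise at $s=1$ and at $s=0$. By \eqref{semi}, all germs which arise have $\delta\geq\delta(A)$. Their centres lie in $Z$, and those with smaller centre lie in $W$ by induction. At $s=1$, the element $\lambda(s)$ acts on the henselisation of $\cX$ at the generic point of $Z$ in the special fibre. So by Lemma \ref{simple}(2), the part of the specialisation with centre $Z$ is $A$.

At $s=0$, the part with centre $Z$ is stable under $\lambda(k^\times)$, as one sees from the automorphisms $s\mapsto cs$. It is also stable under any subtorus fixing $A$. A divisible group acts trivially on a finite set, so each germ in this part is fixed by these subtori. Apply Lemma \ref{negligible}, and repeat for each coordinate. Modulo $W$, we find that $A$ is a sum of $T(k)$-fixed germs with $\delta\geq\delta(A)$. By Lemma \ref{fixed}, we may assume that $A=A(Z,x,a)$.

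We now work modulo negligible elements and germs with $\delta>\delta(a)$, and combine Lemmas \ref{negligible} and \ref{monospec}. If $\tilde x$ are other coordinates for $Z$, the family $(1-s)x+s\tilde x$ shows that $A(Z,x,a)\equiv A(Z,\tilde x,a)$. Next take a subvariety of $X\times\PP^1$ of codimension $r$ dominating $\PP^1$. General linear coordinates are coordinates for all components of its geometric generic fibre and of its fibres over $0$ and $\infty$. So the last two fibres have congruent monomial germs. Hence $Z\mapsto A(Z,x,a)$ factors through $\CH^r(X)/2$, and $A$ is congruent to $0$ or to $v_a$.
\end{proof}

\section{Applications}
In this section we complete the proof of the criterion and apply it to cubic fourfolds and fivefolds.

\subsection{Lifting to a real cubic}
Choose homogeneous coordinates $T_0,\dots,T_{n+1}$ such that the line $T_0=\dots=T_{n-1}=0$ meets $X$ transversally in three points, at which $T_{n+1}\neq0$. Lift the equation of $X$ to a cubic form $f$ over $W(k)$ whose coefficients are algebraically independent over $\mathbb{Q}$. This is possible since each residue class in $W(k)$ is uncountable. Let $\cX=\{f=0\}$.

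Put $x_i=T_{i-1}/T_{n+1}$, and let $Z_r\subset\cX_K$ be the linear section $T_0=\dots=T_{r-1}=0$. In both fibres, every component of this section passes through one of the three points. So $x$ are coordinates for all of these components. Put
$$b_a=A(Z_r,x,a)\in V_K.$$

\begin{proposition}\label{real}
The form $N_K$ vanishes on every element $b_a\otimes\prod_i\gamma_{k_i}(b_{a^{(i)}})$.
\end{proposition}
\begin{proof}
Let $K_0$ be the field generated over $\mathbb{Q}$ by the coefficients of $f$. Embed it in $\mathbb{R}$ so that $f$ is close to $T_0(T_0^2-\sum_{i>0}T_i^2)$. Put $Q=\sum_{i>0}T_i^2-4T_0^2$. Then $f$ and $Q$ have no common real zero, and $f=0$ has a smooth real point with $Q<0$. So $K_0(\cX)$ has an ordering, extending that of $K_0$, in which $Q$ is negative at the generic point $\eta$.

Adjoin a transcendence basis of $K/K_0$ and extend the ordering. A real closure inside $F_K^s$ is the fixed field of an involution $\sigma$. This involution preserves $K$ and $F_K$. It therefore acts on germs, types and rulings. It preserves $N_K$ and fixes each $b_a$.

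Expand the given element in the basis of types. The types not fixed by $\sigma$ occur in pairs and contribute zero. For a fixed type, $\sigma$ acts on the set of rulings, and it suffices to show that it has no fixed point. A fixed ruling gives a genus zero curve over the real closed field $(F^s_K)^\sigma$ with a map to $\cX$. It has one rational point mapping to $\eta$, where $Q<0$. The marked point is another rational point. It maps into $T_0=0$, where $Q>0$. By the intermediate value theorem, $f$ and $Q$ have a common zero over this real closed field. By Tarski's principle they have one over $\mathbb{R}$, which is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{C}]
Suppose that $X$ is ruled. Then $N\neq0$ by Proposition \ref{ruled}. Restrict $N$ to the least size in which it is non-zero, as in \S4. By Lemma \ref{monospec} and Proposition \ref{normalform}, the elements $\spe(b_a)$ span $V$ modulo negligible elements. Monomial germs are admissible, so Propositions \ref{invariance} and \ref{real} show that $N$ vanishes on all elements $\spe(b_a)\otimes\prod\gamma_{k_i}(\spe(b_{a^{(i)}}))$. Hence $N=0$, a contradiction.
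\end{proof}

\subsection{Chow groups}
\begin{lemma}\label{curves}
Numerically trivial cycles of dimension $0$ or $1$ on $X$ form divisible groups. The groups $\CH_0(X)/2$ and $\CH_1(X)/2$ are spanned by $h^n$ and $h^{n-1}$.
\end{lemma}
\begin{proof}
Smooth cubics are separably rationally connected \cite{Ma}, so $\CH_0(X)=\mathbb{Z}$. By \cite{TZ}, lines generate $\CH_1$ of any smooth separably rationally connected Fano complete intersection of index at least $2$. The Fano scheme of lines on $X$ is connected \cite{AK}. So a $1$-cycle of degree zero is algebraically trivial, and algebraically trivial cycles form a divisible group. Finally, $h^n$ and $h^{n-1}$ have degree $3$.
\end{proof}

In particular, every smooth cubic threefold satisfies the hypothesis of Theorem \ref{C}.

\begin{lemma}\label{surfaces}
If $n=4$, the group of numerically trivial cycles in $\CH^2(X)$ is $2$-divisible.
\end{lemma}
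\begin{proof}
A multiple of the diagonal of $X$ decomposes \cite{BS}. After taking an alteration of the divisor in this decomposition, some non-zero multiple of the identity of $\CH^2(X)$ factors through the Picard group of a smooth projective scheme. So a fixed multiple of every numerically trivial class is algebraically trivial. The group in question is therefore the direct sum of a divisible group and a group of finite exponent. It suffices to show that $\CH^2(X)[2]=0$.

The group $\CH^2(X)[2]$ is a quotient of the motivic cohomology group $\HH^3(X,\mathbb{Z}/2(2))$. By \cite{GL} this equals $\HH^1_{\mathrm{Zar}}(X,\Omega^2_{\log})$, which injects into the corresponding \'etale group. Write $Z^i$ and $B^i$ for the sheaves of closed and exact forms. We have $\HH^q(\Omega^p)=0$ for $p\neq q$ and $p+q\neq4$, and $\HH^1(\Omega^1)$ is spanned by $h$ \cite{De}. So the \'etale sequence $0\to\Omega^2_{\log}\to Z^2\to\Omega^2\to0$ reduces us to showing that $\HH^1(Z^2)=0$.

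Since $\HH^2(\cO)=\HH^3(\cO)=0$, we have $\HH^2(B^1)=0$. The Cartier sequence $0\to B^i\to Z^i\to\Omega^i\to0$ then gives $\HH^2(Z^1)=0$. The map $\HH^1(Z^1)\to\HH^1(\Omega^1)$ is surjective, because $h$ is represented by closed forms. Hence $\HH^1(B^2)=0$, and the Cartier sequence gives $\HH^1(Z^2)=0$.
\end{proof}

\subsection{Non-rationality}
We use Matsusaka's theorem \cite[Theorem IV.1.6]{Ko} in the following form. If the geometric generic fibre of a smooth projective family over an integral base is ruled, then so is every geometric fibre.

\begin{proof}[Proof of Theorem \ref{A}]
For a surface $S\subset X$, the cycle $3S-\deg(S)h^2$ is numerically trivial by hypothesis. By Lemma \ref{surfaces}, $\CH^2(X)/2$ is spanned by $h^2$. The other codimensions are covered by $\Pic X=\mathbb{Z}h$ and Lemma \ref{curves}. So $X$ is not ruled, by Theorem \ref{C}.

Addington and Auel \cite{AA} exhibit smooth cubic fourfolds over $\FF_2$ for which no eigenvalue of Frobenius on $\HH^4_{\mathrm{prim}}(X_{\overline{\FF}_2},\mathbb{Q}_\ell(2))$ is a root of unity. These satisfy the hypothesis over $\overline{\FF}_2$. By Matsusaka's theorem the geometric generic cubic fourfold in characteristic $2$ is not ruled, and hence neither is the very general one.
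\end{proof}

\begin{proof}[Proof of Theorem \ref{B}]
Let $X^i$ be the Fermat cubic of dimension $i$. By \cite{SK}, the blow-up $Y$ of $X^2\times X^3$ along $X^1\times X^2$ admits a morphism of degree $3$ onto $X^5$. The surface $X^2$ is rational, so the integral Chow motive of $Y$ is a direct sum of Tate twists of the motives of $X^3$ and of the elliptic curve $X^1$. By Lemma \ref{curves}, numerically trivial cycles on $Y$ form a divisible group.

Let $Z\subset X^5$ have codimension $r$. The even Betti numbers of $X^5$ are all one, so $3Z-\deg(Z)h^r$ is numerically trivial. Pulling back to $Y$ and pushing forward shows that three times this cycle is divisible by $2$. So $\CH^r(X^5)/2$ is spanned by $h^r$, and $X^5$ is not ruled by Theorem \ref{C}. The second statement follows from Matsusaka's theorem.
\end{proof}

\end{document}
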